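\documentclass[10pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=2.35cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}
\setlist[enumerate]{label=\textup{(\roman*)},itemsep=0.15em,topsep=0.25em}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\numberwithin{equation}{section}
\newcommand{\ex}{\mathrm{ex}}
\newcommand{\rk}{\operatorname{rank}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\C}{\mathbb C}
\newcommand{\BB}{\mathbb B}
\newcommand{\VV}{\mathbb V}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cI}{\mathcal I}
\newcommand{\cM}{\mathcal M}
\newcommand{\cT}{\mathcal T}
\newcommand{\one}{\mathbf 1}
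\newcommand{\tr}{^{\mathsf T}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{\bf\Large Tur\'an densities of long tight cycles in every uniformity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every $r\ge3$ and all sufficiently large $\ell$, we prove that the $r$-uniform tight cycle of length $\ell$ has Tur\'an density at most $1/2$, with equality if and only if $r/\gcd(r,\ell)$ is even. When equality holds we also prove stability. For $r=2s\ge4$ and large $\ell\equiv s\pmod r$, we determine the exact Tur\'an number, for large $n$, of the tight cycle with $s-1$ consecutive edges removed. These results extend to all uniformities the $4$-uniform theorems of Sankar and, for long cycles, those of Chen, Hou, Liu, Zhang and Zhao. The main tool is a rank inequality for a generic square-zero operator.
\end{abstract}

\section{Introduction}

An \emph{$r$-graph} $H$ is a family of $r$-element subsets, called edges, of a vertex set $V(H)$. The \emph{Tur\'an number} $\ex(n,F)$ is the largest number of edges in an $n$-vertex $r$-graph with no copy of $F$, and the \emph{Tur\'an density} of $F$ is $\pi(F)=\lim_{n\to\infty}\ex(n,F)/\binom nr$. A \emph{homomorphism} $F\to H$ is a map of vertex sets sending edges to edges. If there is none, $H$ is \emph{$F$-hom-free}.

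For $\ell>r$, the \emph{tight cycle} $C_\ell^r$ has vertices $y_i$ and edges $e_i=\{y_{i+1},\dots,y_{i+r}\}$, where $i\in\mathbb Z/\ell\mathbb Z$. Removing one edge gives $C_\ell^{r-}$. If $r\mid\ell$, then $\pi(C_\ell^r)=0$ by a theorem of Erd\H os~\cite{Erd}. For $r=3$ and $3\nmid\ell$, Kam\v cev, Letzter and Pokrovskiy~\cite{KLP} proved that $\pi(C_\ell^3)=2\sqrt3-3$ for large $\ell$, and Bodn\'ar, Le\'on, Liu and Pikhurko~\cite{BLLP} did so for all $\ell\ge7$. Sankar~\cite{San} developed a framework for arbitrary $r$ and used it to prove that $\pi(C_\ell^4)=1/2$ for large $\ell$ with $4\nmid\ell$. Using flag algebras, Chen, Hou, Liu, Zhang and Zhao~\cite{CHLZZ} obtained the same value for all $\ell\ge10$ with $\ell\equiv2\pmod4$. They also determined $\ex(n,C_\ell^{4-})$ for all $\ell\ge6$ in this residue class and large $n$.

For $r\ge5$ there are exact results on the codegree density~\cite{HLS,MR} and the uniform density~\cite{LSZ} of tight cycles. To our knowledge, however, no nonzero value of $\pi(C_\ell^r)$ has been determined.

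The extremal construction in~\cite{San,CHLZZ} exists in every even uniformity. For even $r$, the \emph{complete odd-bipartite} $r$-graph $\BB(X,Y)$ consists of the $r$-subsets of $X\sqcup Y$ that have an odd number of vertices in $X$. If $|X|=xn$ and $|Y|=(1-x)n$, its density is $\frac12(1-(1-2x)^r)+o(1)$. Hence the largest size $b_r(n)$ of such an $r$-graph on $n$ vertices is $(\frac12+o(1))\binom nr$. Frankl~\cite{Fra} and Keevash and Sudakov~\cite{KS} showed that this construction is extremal for the expanded triangle. Our first theorem says for which long tight cycles it is asymptotically extremal.

\begin{theorem}\label{thm:main}
For every $r\ge3$ there are $\ell_0$ and $c>0$ such that the following hold for all $\ell\ge\ell_0$.
\begin{enumerate}
\item If $r/\gcd(r,\ell)$ is even, then $\pi(C_\ell^r)=1/2$. Moreover, for every $\delta>0$ there is $\xi>0$ such that, for large $n$, every $C_\ell^r$-free $r$-graph with $n$ vertices and at least $(1/2-\xi)\binom nr$ edges differs from a complete odd-bipartite $r$-graph in at most $\delta n^r$ edges.
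\item If $r/\gcd(r,\ell)$ is odd, then $\pi(C_\ell^r)\le1/2-c$.
\end{enumerate}
\end{theorem}

In particular, this gives the density of every long tight cycle when $r$ is a power of two, and of every long tight cycle of odd length when $r$ is even. The parity condition is the one that governs the codegree problem~\cite{HLS,MR}.

\begin{corollary}\label{cor:minus}
For $r\ge3$ and $\ell\ge\ell_0$, we have $\pi(C_\ell^{r-})=1/2$ if and only if $r/\gcd(r,\ell)$ is even and $\gcd(r,\ell)>1$.
\end{corollary}

We also obtain exact results. For $r=2s$, let $F_\ell^r$ be $C_\ell^r$ with the $s-1$ consecutive edges $e_{\ell-s+1},\dots,e_{\ell-1}$ removed. Thus $F_\ell^4=C_\ell^{4-}$.

\begin{theorem}\label{thm:exact}
Let $r=2s\ge4$, let $\ell$ be sufficiently large in terms of $r$, and let $n$ be sufficiently large in terms of $\ell$.
\begin{enumerate}
\item If $r/\gcd(r,\ell)$ is even, the largest $C_\ell^r$-hom-free $r$-graphs on $n$ vertices have $b_r(n)$ edges.
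\item If $\ell\equiv s\pmod r$, then $\ex(n,F_\ell^r)=b_r(n)$.
\end{enumerate}
In both cases every extremal $r$-graph is complete odd-bipartite.
\end{theorem}

For $r=4$, part (i) is due to Sankar~\cite{San} and part (ii) to Chen et al.~\cite{CHLZZ}. The number $s-1$ is best possible: if fewer edges are removed from $C_\ell^r$, then the Tur\'an number exceeds $b_r(n)$ (see Section~\ref{sec:remarks}). We do not compute $\ell_0$, so the results of~\cite{BLLP,CHLZZ} on short cycles are not recovered.

As in~\cite{San}, we study how permutations of the coordinates act on the components of the set of ordered edges. The new ingredient is a matrix indexed by $r$-tuples of vertices. It has square zero, and hence at most half of full rank, while its restriction to the ordered edges is block diagonal with one block per component. For generic parameters, every component that is moved by some transposition gives a nonsingular block, and this yields the bound $1/2$. To prove stability we lower the rank slightly and identify the blocks that become singular. The use of anticommuting matrices is inspired by Huang's proof of the sensitivity conjecture~\cite{Hua} and its weighted form~\cite{Mat}. Bounding the size of a set by the rank of a matrix that respects a graph goes back to Haemers~\cite{Hae}. No computer calculation is needed.

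\paragraph{Organization of the paper.}
Section~\ref{sec:prelim} gives the lower bounds and introduces split hypergraphs. Section~\ref{sec:split} proves a stability theorem for them. Section~\ref{sec:proofs} deduces the results stated above, and Section~\ref{sec:remarks} discusses sharpness and what remains open.

\section{Preliminaries}\label{sec:prelim}

Throughout, $r\ge3$ is fixed, $[r]=\{1,\dots,r\}$, and $V$ is a vertex set of size $n$. Implicit constants depend only on $r$ unless indicated. We write $\alpha\ll\beta$ if $\alpha$ is sufficiently small in terms of $\beta$ and $r$. We use two standard consequences of supersaturation~\cite{Erd,ES} and the hypergraph removal lemma~\cite{RS}.

\begin{lemma}\label{lem:standard}
\begin{enumerate}
\item For all $m\ge1$ and $\beta>0$ there is $\beta'>0$ such that, for large $n$, every $A\subseteq V^r$ with $|A|\ge\beta n^r$ contains $U_1\times\dots\times U_r$ for at least $\beta'n^{mr}$ sequences of pairwise disjoint $m$-sets.
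\item For fixed $F$, every $F$-free $r$-graph on $n$ vertices can be made $F$-hom-free by deleting $o(n^r)$ edges.
\end{enumerate}
\end{lemma}

For even $r$, call an $r$-set of two-colored vertices \emph{odd} or \emph{even} according to the parity of the number of vertices of either color. The first part of the next lemma is the known lower-bound argument; see~\cite{HLS,MR}.

\begin{lemma}\label{lem:parity}
Let $r$ be even, $g=\gcd(r,\ell)$ and $p=r/g$.
\begin{enumerate}
\item If $p$ is even, then in every two-coloring of the vertices of $C_\ell^r$, each residue class modulo $g$ contains an index $i$ with $e_i$ even. Hence $\BB(X,Y)$ is $C_\ell^r$-hom-free. It is also $C_\ell^{r-}$-free if $g>1$, and $F_\ell^r$-free if $g=r/2$.
\item If $p$ is odd, then $C_\ell^r$ has a two-coloring with all edges odd.
\item If $g=1$, then $C_\ell^{r-}$ has a two-coloring with all edges odd.
\end{enumerate}
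\end{lemma}

\begin{proof}
(i) The $\ell/g$ edges in a residue class cover every vertex exactly $p$ times. As $p$ is even and $\ell/g$ is odd, they cannot all be odd. For the last two assertions, use a class from which no edge was removed.

(ii) Give $y_i$ the first color exactly when $g\mid i$.

(iii) Consider the linear map $\mathbb F_2^\ell\to\mathbb F_2^\ell$ sending a coloring to the vector of edge parities. Its kernel consists of the $r$-periodic colorings, which are the two constant ones. Its image consists of vectors of even weight, so it contains all of them. Since $\ell$ is odd, this includes the vectors with exactly one zero.
\end{proof}

Two points of $V^d$ are \emph{adjacent} if they differ in exactly one coordinate. Walks and \emph{components} in a subset of $V^d$ refer to this relation. For an $r$-graph $H$ on $V$, let $\vec H\subseteq V^r$ be the set of all orderings of its edges. The group $\Sym(r)$ permutes the coordinates, and so permutes the components of $\vec H$. We call $H$ \emph{split} if no component of $\vec H$ is mapped to itself by all of $\Sym(r)$. Every subgraph of a split $r$-graph is split.

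The next two lemmas are versions of arguments in~\cite{KLP,San}.

\begin{lemma}\label{lem:walk}
If a component of $\vec H$ is fixed by $\Sym(r)$ and has diameter at most $L$, then $C_\ell^r\to H$ for all $\ell\ge(L+2)r$.
\end{lemma}

\begin{proof}
Write $\ell=qr+k$ with $0\le k<r$, and take a point $x$ of the component. There are points $x=x^0,x^1,\dots,x^q$ of $\vec H$, consecutive ones being equal or adjacent, with $x^q=(x_{r-k+1},\dots,x_r,x_1,\dots,x_{r-k})$. In the concatenation $x^0x^1\cdots x^qx^q$, any $r$ consecutive terms form an edge. The terms in positions $\ell+1,\dots,\ell+r$ are $x_1,\dots,x_r$. So the first $\ell$ terms define the homomorphism.
\end{proof}

\begin{lemma}\label{lem:cut}
For every $\gamma>0$ there is $\ell_1$ such that, for $\ell\ge\ell_1$, every $C_\ell^r$-hom-free $r$-graph on $n$ vertices can be made split by deleting at most $\gamma n^r$ edges.
\end{lemma}

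\begin{proof}
While some $(r-1)$-set lies in at least one but fewer than $\gamma n$ edges, delete these edges. At most $\gamma n^r$ edges are lost. In the remaining $r$-graph, changing the coordinates in turn shows that each ordered edge has at least $(\gamma n)^r$ ordered edges within distance $r$. The balls of radius $r$ around every $(2r+1)$st point of a shortest path are disjoint. Thus each component has diameter at most $(2r+1)\gamma^{-r}$, and Lemma~\ref{lem:walk} applies.
\end{proof}

\section{Stability for split hypergraphs}\label{sec:split}

Say that $H$ is \emph{$\eps$-close to the template} if $r$ is even and there is a partition $V=X\sqcup Y$ with $\bigl||X|-n/2\bigr|\le\eps n$ and $|H\triangle\BB(X,Y)|\le\eps n^r$. This section proves the following.

\begin{theorem}\label{thm:split}
For every $\eps>0$ there is $\gamma>0$ such that, for large $n$, every split $r$-graph with $n$ vertices and at least $(1/2-\gamma)\binom nr$ edges is $\eps$-close to the template. In particular, no such $r$-graph exists when $r$ is odd.
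\end{theorem}

\subsection{A rank inequality}

We give $\C^{V^d}=(\C^V)^{\otimes d}$ the \emph{bilinear} form $\langle\phi,\psi\rangle=\sum_x\phi(x)\psi(x)$, with no conjugation. For $A\subseteq V^d$, let $\C^A$ be the subspace of functions supported on $A$, and let $\one_x$ be the indicator of a point $x$. Fix real symmetric $N\times N$ matrices $\sigma_1,\dots,\sigma_r$ with
\[
\sigma_k^2=I\qquad\text{and}\qquad\sigma_j\sigma_k=-\sigma_k\sigma_j\quad(j\ne k).
\]
For example, take $N=2^r$ and $\sigma_k=\left(\begin{smallmatrix}1&0\\0&-1\end{smallmatrix}\right)^{\otimes(k-1)}\otimes\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)\otimes I_2^{\otimes(r-k)}$.

For $1\le t<n/2$, let $\cI_t$ be the set of complex $V\times[t]$ matrices $B$ of rank $t$ with $B\tr B=0$. By Witt's theorem, $\cI_t$ is a single orbit of the connected group $SO_n(\C)$, so it is a smooth irreducible variety. A property is \emph{generic} if it holds on a nonempty Zariski-open set. Finitely many generic properties hold together generically.

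Order $V$, and let $\VV_t$ be the real space of vectors in $\C^V$ whose first $t$ entries are purely imaginary and whose other entries are real. On $\VV_t$ the form is real, of signature $(n-t,t)$. Call $B\in\cI_t$ \emph{admissible} if its columns lie in $\VV_t$. Write $B_U$ for the submatrix with rows in $U$.

\begin{fact}\label{fact:frames}
\begin{enumerate}
\item If $|U|\le n-t$, then $B\mapsto B_U$ maps $\cI_t$ onto a Zariski-dense set of $U\times[t]$ matrices. In particular, any $t$ rows of a generic $B\in\cI_t$ are linearly independent.
\item The admissible matrices are Zariski dense in $\cI_t$.
\item For admissible $B$, the form is positive semidefinite on $Z(B)=\{z\in\VV_t:B\tr z=0\}$.
\end{enumerate}
\end{fact}

\begin{proof}
(i) We may assume $|U|=n-t$. For a generic $U\times[t]$ matrix $A$, the symmetric matrix $-A\tr A$ is nonsingular. It therefore equals $A'^{\mathsf T}A'$ for a nonsingular $t\times t$ matrix $A'$, which supplies the remaining rows.

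(ii) These are the real points of $\cI_t$ for the real structure $\VV_t$, and such points clearly exist. The real points of a smooth irreducible variety are Zariski dense whenever there is one.

(iii) If $z\in Z(B)$ and $\langle z,z\rangle<0$, then $z$ and the columns of $B$ span a negative semidefinite subspace of dimension $t+1$. This contradicts the signature.
\end{proof}

Given $B_1,\dots,B_r\in\cI_t$, let $Q_k$ be the operator on $(\C^V)^{\otimes r}$ that applies $B_kB_k\tr$ to the $k$th factor, and put
\[
M=\sum_{k=1}^r\sigma_k\otimes Q_k .
\]
For $A\subseteq V^r$, let $M_A$ be the principal submatrix of $M$ corresponding to $\C^N\otimes\C^A$. Define
\[
\nu_t(A)=\frac1N\min_{B_1,\dots,B_r\in\cI_t}\dim\ker M_A .
\]
The minimum is attained generically. It is unchanged if each $B_k$ ranges over the closure of $\cI_t$. For $t'\le t$, this closure contains every scalar multiple of a member of $\cI_{t'}$, padded with zero columns: extend the matrix to a member of $\cI_t$, and scale the new columns to zero.

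\begin{lemma}\label{lem:rank}
\begin{enumerate}
\item For every $A\subseteq V^r$,
\[
|A|\le\frac{n^r-(n-2t)^r}{2}+\sum_{\cC}\nu_t(\cC),
\]
where the sum is over the components of $A$.
\item If $t\le|W_k|\le n-t$ for all $k$, then $\nu_t(W_1\times\dots\times W_r)\le\prod_k(|W_k|-t)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The operators $Q_k$ commute and have square zero, while the $\sigma_k$ anticommute. Hence $M^2=0$. The Jordan form of $B_kB_k\tr$ has $t$ blocks of size two and $n-2t$ blocks of size one. The blocks of size one give a subspace of dimension $N(n-2t)^r$ on which $M$ vanishes. This subspace has an $M$-invariant complement, on which $M$ has at most half of full rank. Thus
\[
\rk M\le \tfrac N2\bigl(n^r-(n-2t)^r\bigr).
\]
On the other hand, $M$ has nonzero entries only between equal or adjacent points. So $M_A$ is the direct sum of the matrices $M_\cC$, and generically its rank is $N|A|-N\sum_\cC\nu_t(\cC)$.

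(ii) For $A=W_1\times\dots\times W_r$, the matrix $M_A$ depends only on the matrices $(B_k)_{W_k}$. By Fact~\ref{fact:frames}(i), its generic nullity is at most its nullity when these are real matrices of rank $t$. In that case $M_A$ is real symmetric and $M_A^2=I_N\otimes\sum_kG_k^2$, where $G_k$ applies $(B_k)_{W_k}(B_k)_{W_k}\tr$ to the $k$th factor. The common kernel of the $G_k$ has dimension $\prod_k(|W_k|-t)$.
\end{proof}

We need two more observations from linear algebra. The \emph{radical} of a symmetric bilinear form is the kernel of its matrix.

\begin{lemma}\label{lem:linalg}
\begin{enumerate}
\item Let $f,f'$ be symmetric bilinear forms on a finite-dimensional complex space. If $f'$ is nondegenerate on the radical of $f$, then $f+\lambda f'$ is nondegenerate for some $\lambda$.
\item Let $G(b)$ and $T(b)$ be matrices whose entries are real polynomials in $b\in\C^m$, with $G(b)$ symmetric. Suppose that $\ker T(b)\subseteq\ker G(b)$ for all $b$, with equality for real $b$. Then, for generic $b$, we have $\ker G(b)=\ker T(b)$, and the standard bilinear form is nondegenerate on this space.
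\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $K$ be the radical and $K'$ a complement. In a corresponding basis,
\[
\det(f+\lambda f')=\lambda^{\dim K}\bigl(\det f|_{K'}\det f'|_K+O(\lambda)\bigr)\qquad(\lambda\to0).
\]

(ii) We always have $\rk G^2\le\rk G\le\rk T$, with equality throughout for real $b$. The maximum rank of $T$ is attained at a real point, so equality holds generically. Then $\ker G=\ker T$, and $\ker G$ meets $\operatorname{im}G=(\ker G)^\perp$ trivially.
\end{proof}

\subsection{Components with positive nullity}

For $X\subseteq V$ and $S\subseteq[r]$, define the box
\[
\Pi(X,S)=\{x\in V^r:x_k\in X\text{ if and only if }k\in S\}.
\]
When $t$ is close to $n/2$, a component of a split $r$-graph can contribute to the sum in Lemma~\ref{lem:rank}(i) only by nearly containing a balanced box.

\begin{proposition}\label{prop:key}
For every $\eta>0$ there is $\delta>0$ such that the following holds for large $n$. Let $H$ be split, let $(1/2-\delta)n\le t<n/2$, and let $\cC$ be a component of $\vec H$ with $\nu_t(\cC)>0$. Then there are $X\subseteq V$ and $S\subseteq[r]$ with $\bigl||X|-n/2\bigr|\le\eta n$ and $|\Pi(X,S)\setminus\cC|\le\eta n^r$.
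\end{proposition}

\begin{proof}
Choose constants
\[
1/n\ll\delta=\delta_2\ll\eta_2\ll\delta_3\ll\eta_3\ll\dots\ll\delta_r\ll\eta_r\ll\min\{\eta,1/r\}.
\]
Put $t_k=\lfloor(1/2-\delta_k)n\rfloor$ for $k\ge2$, and $t_1=t_2$. All of these are at most $t$.

Call $i,j\in[r]$ equivalent if $i=j$ or the transposition $(i\,j)$ fixes $\cC$. This is an equivalence relation, and it has at least two classes because $H$ is split. Relabel the coordinates so that $1$ and $2$ are inequivalent, and let $S$ be the complement of the class of $2$. Distinct components contain no equal or adjacent points. Therefore
\begin{equation}\label{eq:sep}
\text{if $i\in S$, $j\notin S$ and $x,x'\in\cC$, then $x$ and $(i\,j)x'$ differ in at least two coordinates.}
\end{equation}

For $z\in V^{r-2}$, let $D_z=\{(u,w):(u,w,z)\in\cC\}$, and let $X_z$ and $Y_z$ be its two projections. By \eqref{eq:sep}, $X_z\cap Y_z=\varnothing$. Call $z$ \emph{rich} if $|D_z|>t_2^2$. In that case $|X_z|=n/2+O(\sqrt\delta)n$, and $D_z$ contains all but $O(\delta)n^2$ points of $X_z\times(V\setminus X_z)$.

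Suppose that $z,z'$ are rich and adjacent. By \eqref{eq:sep}, no $(u,w)\in D_z$ has $(w,u)\in D_{z'}$. Hence $|X_z\setminus X_{z'}|\,|X_{z'}\setminus X_z|=O(\delta)n^2$. The two factors differ by $O(\sqrt\delta)n$, so
\begin{equation}\label{eq:adjacent}
|X_z\triangle X_{z'}|\le\eta_2n .
\end{equation}

We build the box one coordinate at a time. Put $W_k(X)=X$ for $k\in S$, and $W_k(X)=V\setminus X$ otherwise. For $2\le d\le r$ and $y\in V^{r-d}$, a \emph{$d$-block over $y$} is a nonempty set $\cD\subseteq V^{d-2}$, together with a set $X\subseteq V$ called its \emph{side}, such that
\begin{itemize}
\item for each $z\in\cD$, the point $(z,y)$ is rich and $|X_{(z,y)}\triangle X|\le\eta_dn$;
\item $|\cD\triangle(W_3(X)\times\dots\times W_d(X))|\le\eta_dn^{d-2}$.
\end{itemize}
Here $V^0$ is a single point, so each rich $y$ has a $2$-block over it, with side $X_y$. For any $d$-block we have $|X|=n/2+O(\eta_d)n$, and
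\begin{equation}\label{eq:block}
(x,y)\in\cC\text{ for all but $O(\eta_d)n^d$ points }x\in W_1(X)\times\dots\times W_d(X).
\end{equation}
It therefore suffices to find an $r$-block.

\begin{claim}\label{clm:classes}
Let $2\le d<r$ and $y\in V^{r-d-1}$. Suppose that for each $v\in V$ we are given a family of pairwise disjoint $d$-blocks over $(v,y)$. Among all these blocks, having a common point is an equivalence relation. Each class has the form $(\cD_v)_{v\in U}$, where $\cD_v$ lies over $(v,y)$ and $|U|\le n-t_{d+1}$. If $|U|>t_{d+1}$, then $\bigcup_{v\in U}\cD_v\times\{v\}$ is a $(d+1)$-block over $y$.
\end{claim}

\begin{proof}
If two blocks meet, then their sides differ in at most $3\eta_dn$ vertices, by \eqref{eq:adjacent}. Conversely, suppose that the sides differ in at most $6\eta_dn$ vertices. Then both blocks are within $O(\eta_d)n^{d-2}$ points of the same product set, which has at least $(n/3)^{d-2}$ points. So they meet. This proves transitivity. A class has at most one block over each $(v,y)$, because those blocks are disjoint.

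Fix a class, and let $X$ be the side of one of its blocks. Then \eqref{eq:block} holds with this $X$ over every $(v,y)$ with $v\in U$. Choose $i\in\{1,2\}$ so that exactly one of $i$ and $d+1$ lies in $S$, and put
\[
U'=U\setminus W_{d+1}(X)=U\cap W_i(X).
\]
If $U'\neq\varnothing$, choose $x\in W_1(X)\times\dots\times W_d(X)$ and $v,v'\in U'$ uniformly and independently. Obtain $x'$ from $x$ by replacing its $i$th coordinate with $v'$. By \eqref{eq:sep}, applied to $(i\ \ d+1)$, the points $(x',v,y)$ and $(x,v',y)$ cannot both lie in $\cC$. By \eqref{eq:block}, they lie outside $\cC$ with probabilities $O(\eta_dn/|U'|)$ and $O(\eta_d)$, respectively. Hence $|U'|=O(\eta_d)n$.

It follows that $|U|\le n/2+O(\eta_d)n\le n-t_{d+1}$. If $|U|>t_{d+1}$, then $|U\triangle W_{d+1}(X)|=O(\delta_{d+1})n$, and the union is a $(d+1)$-block with side $X$.
\end{proof}

We now choose admissible matrices $B_k\in\cI_{t_k}$ in turn. Define $Q_k$ as before, and put $q_k(\phi,\psi)=\langle\phi,Q_k\psi\rangle$. We regard $\sigma_k\otimes q_k$ as a symmetric form on $\C^N\otimes\C^\cC$.

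\begin{claim}\label{clm:radicals}
The $B_k$ can be chosen so that there are subspaces $\C^\cC\supseteq K_2\supseteq\dots\supseteq K_r$ with the following properties.
\begin{enumerate}[label=\textup{(\alph*)}]
\item The radical of $\sigma_1\otimes q_1+\sigma_2\otimes q_2$ on $\C^N\otimes\C^\cC$ is $\C^N\otimes K_2$. For $2\le d<r$, the radical of $q_{d+1}$ restricted to $K_d$ is $K_{d+1}$.
\item For each $d$ there is a real subspace $P_d\subseteq\VV_{t_1}\otimes\dots\otimes\VV_{t_d}$ on which $\langle\cdot,\cdot\rangle$ is positive semidefinite, and
\[
K_d=\bigoplus_{y\in V^{r-d}}\ \bigoplus_{\cD}K_\cD\otimes\one_y .
\]
Here $\cD$ ranges over a possibly empty family of pairwise disjoint $d$-blocks over $y$. Each $K_\cD\subseteq\C^{V^2\times\cD}$ is the complex span of a subspace of $P_d$ on which $\langle\cdot,\cdot\rangle$ is positive definite.
\end{enumerate}
\end{claim}

\begin{proof}
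\emph{The case $d=2$.} The form $\sigma_1\otimes q_1+\sigma_2\otimes q_2$ is a direct sum of forms on the spaces $\C^N\otimes\C^{D_z}$. Fix $z$. For $k=1,2$, let $T_k$ be the restriction to $\C^{D_z}$ of the map that applies $B_k\tr$ to the $k$th factor. The matrix of the summand is
\[
G=\sigma_1\otimes T_1\tr T_1+\sigma_2\otimes T_2\tr T_2 .
\]

Suppose first that $|X_z|\le t_2$. If $(B_1)_{X_z}$ is real with independent rows, then $T_1\tr T_1$ is positive definite. By Fact~\ref{fact:frames}(i), it is thus nonsingular for generic $B_1$. Scaling $B_2$ towards zero shows that $G$ is generically nonsingular. The case $|Y_z|\le t_2$ is symmetric.

Otherwise, since $X_z$ and $Y_z$ are disjoint, both have size at most $n-t_2$. Suppose that $(B_1)_{X_z}$ and $(B_2)_{Y_z}$ are real, and let $\phi\in\ker G$ be real. As $\sigma_1\sigma_2$ is skew-symmetric,
\[
0=\langle\phi,(\sigma_1\otimes I)G\phi\rangle=\|(I\otimes T_1)\phi\|^2 .
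\]
Likewise $(I\otimes T_2)\phi=0$. Put $L_z=\ker T_1\cap\ker T_2$. By Lemma~\ref{lem:linalg}(ii) and Fact~\ref{fact:frames}(i), for generic $(B_1,B_2)$ we have $\ker G=\C^N\otimes L_z$, and $\langle\cdot,\cdot\rangle$ is nondegenerate on $L_z$. These two statements also hold in the first case, with $L_z=0$.

By Fact~\ref{fact:frames}(ii), we can choose admissible $B_1,B_2$ that have these properties for every $z$ and in which any $t_2$ rows are independent. Put $P_2=Z(B_1)\otimes Z(B_2)$, which is positive semidefinite by Fact~\ref{fact:frames}(iii). The equations defining $L_z$ are real for the real structure $\VV_{t_1}\otimes\VV_{t_2}$. So $L_z$ is the complex span of $L_z\cap P_2$, on which the form is semidefinite and nondegenerate, hence definite. Every nonzero row or column of an element of $L_z$ has more than $t_2$ nonzero entries. Thus $L_z\ne0$ only if $z$ is rich, as required.

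\smallskip
\emph{From $d$ to $d+1$.} Let $E$ be the quotient of $P_d$ by the radical of its form. This is a Euclidean space. The quotient map $\phi\mapsto\bar\phi$ extends to complex spans, preserves the form, and is injective on each $K_\cD$.

Write $B=B_{d+1}$, and let $B_v$ denote its row at $v$. For each $y\in V^{r-d-1}$, divide the blocks over the points $(v,y)$ into classes as in Claim~\ref{clm:classes}. Blocks in different classes are disjoint. So $q_{d+1}$ on $K_d$ is a direct sum of forms, one for each $y$ and each class $(\cD_v)_{v\in U}$, on the space
\[
L=\bigoplus_{v\in U}K_{\cD_v}\otimes\one_v .
\]
Define $T:L\to(E\otimes\C)\otimes\C^{t_{d+1}}$ by $T\bigl(\sum_v\phi_v\otimes\one_v\bigr)=\sum_v\bar\phi_v\otimes B_v$. Then $q_{d+1}(\phi,\psi)=\langle T\phi,T\psi\rangle$ on $L$.

Take orthonormal bases of $E$ and of the positive definite spaces that span the $K_{\cD_v}$. In these bases, the entries of $T$ are real linear forms in the entries of $B_U$, and $q_{d+1}$ has matrix $T\tr T$. Since $|U|\le n-t_{d+1}$, we may again use Lemma~\ref{lem:linalg}(ii) and Fact~\ref{fact:frames}(i). For generic $B$, the radical of $q_{d+1}$ on $L$ is therefore $\ker T$, and $\langle\cdot,\cdot\rangle$ is nondegenerate on $\ker T$.

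Choose an admissible $B$ that has these properties for every class and in which any $t_{d+1}$ rows are independent. Let $P_{d+1}$ be the preimage of $E\otimes Z(B)$ under the map $P_d\otimes\VV_{t_{d+1}}\to E\otimes\VV_{t_{d+1}}$. It is positive semidefinite by Fact~\ref{fact:frames}(iii). As $B$ is admissible, $T$ is real for the real structure $L\cap(P_d\otimes\VV_{t_{d+1}})$. Hence $\ker T$ is the complex span of a subspace of $P_{d+1}$. The form on this subspace is nondegenerate, so it is positive definite.

Finally, if $|U|\le t_{d+1}$, then the rows $B_v$ with $v\in U$ are independent, and $\ker T=0$. Otherwise $\cD=\bigcup_v\cD_v\times\{v\}$ is a $(d+1)$-block by Claim~\ref{clm:classes}, and we set $K_\cD=\ker T$. Different classes give disjoint blocks, which completes the induction.
\end{proof}

Suppose that $K_r=0$. We claim that, for $d=r,r-1,\dots,2$, some linear combination of the forms $\sigma_k\otimes q_k$ with $k>d$ is nondegenerate on $\C^N\otimes K_d$. This is vacuous for $d=r$. The step from $d$ to $d-1$ is Lemma~\ref{lem:linalg}(i), because $\C^N\otimes K_d$ is the radical of $\sigma_d\otimes q_d$ on $\C^N\otimes K_{d-1}$.

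One more application of that lemma gives a nondegenerate form $\sum_{k=1}^r\lambda_k\sigma_k\otimes q_k$ on $\C^N\otimes\C^\cC$. Its matrix is $M_\cC$ for the matrices $\sqrt{\lambda_k}B_k$, which after padding lie in the closure of $\cI_t$. This contradicts $\nu_t(\cC)>0$. Hence $K_r\ne0$, and an $r$-block exists by Claim~\ref{clm:radicals}(b).
\end{proof}

\subsection{Proof of Theorem~\ref{thm:split}}

Suppose that the theorem fails for some $\eps$. Then there is a sequence of split $r$-graphs $H$ with $n\to\infty$ and $|\vec H|\ge(1/2-o(1))n^r$, none of which is $\eps$-close to the template. We pass to subsequences freely. Write $t(\delta)=\lceil(1/2-\delta)n\rceil$.

For each fixed small $\delta>0$ and large $n$, Lemma~\ref{lem:rank}(i) gives a component with $\nu_{t(\delta)}>0$. Apply Proposition~\ref{prop:key} with $\eta$ tending slowly to zero. We obtain sets $X$ with $|X|=(1/2+o(1))n$ such that $\vec H$ contains all but $o(n^r)$ points of $\Pi(X,S)$ for some $S$. Call every $S\subseteq[r]$ with this property \emph{full}. We may assume that $\vec H$ misses $\Omega(n^r)$ points of each box that is not full. Whether $S$ is full depends only on $|S|$.

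Let $S$ be full. Join two random points of $\Pi(X,S)$ by changing their coordinates in turn. The resulting walk lies in $\vec H$ with probability $1-o(1)$. Hence a single component $\cC_S$ contains all but $o(n^r)$ points of the box. We have $\tau\cC_S=\cC_{\tau S}$ for $\tau\in\Sym(r)$, so $\cC_S$ is fixed by every permutation that preserves $S$. Since $H$ is split, it follows that $S\ne\varnothing,[r]$. It also follows that $\cC_S\ne\cC_{\tau S}$ for every transposition $\tau$ that does not preserve $S$.

Next we show that
\begin{equation}\label{eq:empty}
\text{if $S$ is full and $|S'|=|S|\pm1$, then $|\vec H\cap\Pi(X,S')|=o(n^r)$.}
\end{equation}
By symmetry, assume $|S'|=|S|+1\ge2$, and take distinct $i,j\in S'$. All but $o(n^r)$ points of $\Pi(X,S')$ are adjacent both to a point of $\cC_{S'\setminus\{i\}}$ and to a point of $\cC_{S'\setminus\{j\}}$. These components are distinct, so such points do not lie in $\vec H$. In particular, the full sets form an independent set in the $r$-dimensional cube.

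Obtain $H'$ from $H$ by deleting each edge $e$ for which $|e\cap X|$ is within one of the size of a full set. Then $H'$ is split. We claim that there is a fixed $\delta>0$ such that, for large $n$, all components of $\vec{H'}$ have $\nu_{t(\delta)}=0$.

If not, Proposition~\ref{prop:key} gives a subsequence along which $\vec{H'}$ contains all but $o(n^r)$ points of a box $\Pi(X',S')$ with $|X'|=(1/2+o(1))n$. We may assume that $|X\cap X'|/n\to\alpha$. If $\alpha=1/2$ or $\alpha=0$, then $S'$ or its complement is full, and $\Pi(X',S')$ almost coincides with the corresponding full box. If $0<\alpha<1/2$, then $X$ and $X'$ divide $V$ into four sets of linear size, so $\Pi(X',S')$ meets every full box in $\Omega(n^r)$ points. Both cases are impossible, because $\vec{H'}$ avoids the full boxes.

Let $h$ be the number of full sets, and let $A$ be the union of $\vec{H'}$ and the $h$ full boxes. The components of $A$ are these boxes and the components of $\vec{H'}$. By \eqref{eq:empty}, $|A|\ge(1/2-o(1))n^r$. Both parts of Lemma~\ref{lem:rank}, with $t=t(\delta)$, now give
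\[
\frac12\le\frac{1-(2\delta)^r}{2}+h\delta^r+o(1).
\]
Thus $h\ge2^{r-1}$. The only independent sets of this size in the cube are its two parity classes. Neither $\varnothing$ nor $[r]$ is full, so $r$ is even and the full sets are exactly those of odd size. By \eqref{eq:empty}, $|H\triangle\BB(X,V\setminus X)|=o(n^r)$, a contradiction. \qed

\section{Proofs of Theorems~\ref{thm:main} and~\ref{thm:exact}}\label{sec:proofs}

Theorem~\ref{thm:split} and Lemma~\ref{lem:cut} leave an error term that tends to zero only as $\ell\to\infty$. We remove it by comparing extra edges with missing edges, following the general plan of~\cite{KS,San,CHLZZ}. In the first two subsections, $r\ge4$ is even.

\subsection{A local obstruction}

An \emph{$m$-defect} is an $r$-graph of the following form. Take disjoint $m$-sets $U_0,\dots,U_{r-1}$ and a further vertex $v$. Give each $U_i$ one of two colors, with $U_0$ and $U_1$ colored differently. Choose $u_i\in U_i$ for each $i\ne1$. The edges are
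\begin{enumerate}[label=\textup{(D\arabic*)}]
\item all odd $r$-subsets of $U=U_0\cup\dots\cup U_{r-1}$;
\item all sets $\{w_1,\dots,w_{r-1},v\}$ with $w_i\in U_i$ for every $i$;
\item the set $e^*=\{u_0,u_2,\dots,u_{r-1},v\}$.
\end{enumerate}

\begin{lemma}\label{lem:defect}
\begin{enumerate}
\item There is $\ell_2$ such that, for $\ell\ge\ell_2$, the cycle $C_\ell^r$ has a homomorphism to every $r$-defect.
\item If $r=2s$, $\ell\equiv s\pmod r$ and $\ell\ge7s$, then every $\ell$-defect contains $F_\ell^r$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) An odd set has at most $r-1$ vertices of each color, and $U$ has at least $r$. So all ordered (D1)-edges with a given sequence of colors lie in one component.

Start from $(u_0,u_2,\dots,u_{r-1},v)$. We reach a (D1)-edge by replacing $v$ with a suitable vertex of $U$. We reach another by first replacing $u_0$ with a vertex of $U_1$ and then replacing $v$. The two color sequences differ exactly in positions $1$ and $r$. The component is fixed by the transposition of any two positions that have the same color in one of these sequences. It is therefore fixed by $(1\,k)$ and $(k\,r)$ for all $1<k<r$, and so by $\Sym(r)$. Its diameter is at most $(r^2+1)^r$, and Lemma~\ref{lem:walk} applies.

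(ii) Write $\ell=(2q+1)s$, so that $q\ge3$. The edges of $F_\ell^r$ are the sets of $r$ consecutive terms in a sequence $I_0I_1\cdots I_{2q}I_{2q+1}$, where each $I_j$ has length $s$ and $I_{2q+1}=I_0$.

Color $v$ so that $e^*$ is even, and let $\chi\in\mathbb F_2$ denote color. The colors of $u_2,\dots,u_{r-1}$ sum to $\chi(u_0)+\chi(v)$, and their number is even and positive. So two of these vertices, $w$ and $w'$, satisfy $\chi(w)+\chi(w')=\chi(u_0)+\chi(v)$, and the others split into monochromatic pairs. Order $e^*$ with $u_0,w',w,v$ in positions $1,s,s+1,2s$, and with the monochromatic pairs in positions $k,k+s$ for $1<k<s$. Let $\mathbf a,\mathbf b\in\mathbb F_2^s$ be the color vectors of the two halves. Then $\mathbf a+\mathbf b$ is $0$ or $\one_1+\one_s$. Put $j=2$ in the first case and $j=3$ in the second.

Place $e^*$ on $I_jI_{j+1}$. Color $I_{j+2},I_{j+3},\dots$ alternately with $\mathbf a+\one_1$ and $\mathbf b$. Color $I_{j-1},I_{j-2},\dots$ alternately with $\mathbf b+\one_s$ and $\mathbf a$. By the choice of $j$, the intervals $I_0$ and $I_{2q+1}$ receive the same colors. Every edge other than $I_jI_{j+1}$ is odd.

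It remains to choose distinct vertices. Fill the position after $v$ from $U_1$. Fill each of the next $r-2$ positions from the set $U_i$ containing the vertex $r$ positions earlier. These positions lie in $I_{j+2}I_{j+3}$, and $j+3\le2q$. Fill all other positions from $U$ according to their colors. The edges through $v$ are then of type (D2) or (D3), and the others are of type (D1).
\end{proof}

\subsection{Comparing extra and missing edges}

\begin{lemma}\label{lem:clean}
For every $m$ there is $\eps>0$ such that the following holds for large $n$. Suppose that $H$ contains no $m$-defect, is $\eps$-close to the template, and has minimum degree at least $(1/2-\eps)\binom{n-1}{r-1}$. Then some complete odd-bipartite $r$-graph $\cT$ on $V$ satisfies
\begin{equation}\label{eq:clean}
|H\triangle\cT|\le3\bigl(b_r(n)-|H|\bigr).
\end{equation}
\end{lemma}

\begin{proof}
Choose constants
\[
1/n\ll\eps\ll\beta\ll\beta_1\ll\mu_2\ll\beta_2\ll\dots\ll\mu_r\ll\beta_r\ll1/m .
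\]
Let $X_0\sqcup Y_0$ be the partition witnessing closeness, and let $\chi:V\to\mathbb F_2$ be the indicator of $X_0$.

\begin{claim}\label{clm:vertex}
There is a partition $V=X\sqcup Y$ with $|X|,|Y|\ge n/3$ such that every vertex lies in fewer than $\beta_1n^{r-1}$ members of $H\triangle\BB(X,Y)$.
\end{claim}

\begin{proof}
Fix $v\in V$. For $z\in V^{r-2}$, let $a(z)$ and $a'(z)$ count the vertices $w$ in $X_0$ and in $Y_0$, respectively, with $(v,z,w)\in\vec H$. We first show that
\begin{equation}\label{eq:mixed}
\sum_za(z)a'(z)\le\beta n^r .
\end{equation}
If not, at least $2^{-r}\beta n^r$ of the tuples $(w,w',z)$ counted by this sum have the same color sequence. By Lemma~\ref{lem:standard}(i), these tuples contain $\beta'n^{mr}$ products $U_0\times\dots\times U_{r-1}$ of disjoint $m$-sets, where $\beta'=\beta'(\beta,m,r)>0$. Only $O_m(\eps)n^{mr}$ of these products have a member of $\BB(X_0,Y_0)\setminus H$ inside $\bigcup_iU_i$. Any other product gives an $m$-defect together with $v$, a contradiction.

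By \eqref{eq:mixed}, the average of $\min\{a,a'\}$ is at most $\sqrt\beta\,n$. By the degree condition, the average of $a+a'$ is at least $(1/2-2\eps)n$. Define $f:V^{r-1}\to\mathbb F_2$ by
\[
f(x)=\one_{\vec H}(v,x)+\chi(x_1)+\dots+\chi(x_{r-1}).
\]
For fixed $z$, the function $f(z,\cdot)$ differs from a constant at no more than
\[
\min\{a(z),a'(z)\}+(1/2+\eps)n-\max\{a(z),a'(z)\}
\]
points. The average of this quantity is $O(\sqrt\beta)n$. As $f$ is symmetric, resampling any one coordinate of a random $x$ changes $f(x)$ with probability $O(\sqrt\beta)$. Resampling all coordinates in turn shows that $f$ equals a constant $f_v$ outside a set of $O(\sqrt\beta)n^{r-1}$ points.

Thus the edges through $v$ agree, up to $O(\sqrt\beta)n^{r-1}$ exceptions, with those of the template in which $v$ has color $f_v$. Put $X=\{v:f_v=1\}$ and $Y=V\setminus X$. Each vertex of $X\triangle X_0$ lies in $\Omega(n^{r-1})$ members of $H\triangle\BB(X_0,Y_0)$. Hence $|X\triangle X_0|=O(\eps)n$, and the claim follows.
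\end{proof}

Put $\cT=\BB(X,Y)$, $\cB=H\setminus\cT$ and $\cM=\cT\setminus H$. For $R\subseteq V$, let $d_\cB(R)$ and $d_\cM(R)$ count the members of $\cB$ and $\cM$ that contain $R$. Call a set $R$ with $1\le|R|\le r$ \emph{heavy} if $d_\cB(R)\ge\beta_{|R|}n^{r-|R|}$. Every member of $\cB$ is heavy. By Claim~\ref{clm:vertex}, no single vertex is heavy.

\begin{claim}\label{clm:heavy}
Every heavy set $R$, of size $j$ say, has a proper subset $R'$ with $d_\cM(R')\ge\mu_jn^{r-|R'|}$.
\end{claim}

\begin{proof}
Suppose not. Write $R=\{u_0,u_2,\dots,u_{j-1},v\}$, which is possible as $j\ge2$. A fraction at least $1/(r+1)$ of the members of $\cB$ containing $R$ have the same number of vertices in $X$. Prescribe colors for new vertices $u_j,\dots,u_{r-1}$ so that $e^*=\{u_0,u_2,\dots,u_{r-1},v\}$ has this number. Give $U_i$ the color of $u_i$ for $i\ne1$, and give $U_1$ the color opposite to that of $u_0$.

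Keeping $R$ fixed, choose all other vertices of an $m$-defect independently and uniformly from the prescribed parts $X$ and $Y$. All vertices are distinct with probability $1-o(1)$, and $e^*\in\cB$ with probability at least $\beta_j/(r+1)$. Every other edge of the defect is odd and does not contain both $u_0$ and $v$. Its fixed vertices therefore form a proper subset of $R$, so it belongs to $\cM$ with probability $O(\mu_j)$. Since $\mu_j\ll\beta_j,1/m$, with positive probability we obtain an $m$-defect in $H$, a contradiction.
\end{proof}

Given $e\in\cB$, apply Claim~\ref{clm:heavy} to a minimal heavy subset $R$ of $e$, and let $j=|R|$. The resulting set $R'$ is not heavy, so
\[
d_\cB(R')\le\beta_{j-1}n^{r-|R'|}\le2^{-r-1}d_\cM(R').
\]
If $R'=\varnothing$, the first inequality follows from Claim~\ref{clm:vertex}. Sum over the distinct sets $R'$ obtained in this way. Every member of $\cB$ contains one of them, and every member of $\cM$ contains at most $2^r$. Hence $|\cB|\le|\cM|/2$, and
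\[
|H\triangle\cT|=|\cM|+|\cB|\le3(|\cM|-|\cB|)=3(|\cT|-|H|)\le3(b_r(n)-|H|).\qedhere
\]
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:standard}(ii), it suffices to prove the upper bounds and the stability statement for $C_\ell^r$-hom-free $r$-graphs. Theorem~\ref{thm:split} and Lemma~\ref{lem:cut} give the following.
\begin{quote}
$(*)$\quad For every $\eps>0$ there are $\gamma\in(0,\eps)$ and $\ell_3$ such that, for $\ell\ge\ell_3$ and large $n$, every $C_\ell^r$-hom-free $r$-graph with $n$ vertices and at least $(1/2-\gamma)\binom nr$ edges is $\eps$-close to the template.
\end{quote}
For odd $r$, this proves the theorem. So let $r$ be even. Fix $\eps$ small enough for Lemma~\ref{lem:clean} with $m=r$. Make it also so small that every large $r$-graph that is $\eps$-close to the template contains a complete odd-bipartite $r$-graph with two parts of size $2r$. Take $\gamma$ and $\ell_3$ from $(*)$, and put $\ell_0=\max\{\ell_2,\ell_3,4r\}$.

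Suppose that $r/\gcd(r,\ell)$ is odd. Let $\ell'\equiv\ell\pmod r$ with $r<\ell'\le2r$. Repeating a block of $r$ consecutive vertices shows that $C_\ell^r\to C_{\ell'}^r$. By Lemma~\ref{lem:parity}(ii), every large $r$-graph that is $\eps$-close to the template contains $C_{\ell'}^r$. So (ii) holds with $c=\gamma$.

Now suppose that $r/\gcd(r,\ell)$ is even. Lemma~\ref{lem:parity}(i) gives $\pi(C_\ell^r)\ge1/2$. Let $H$ be $C_\ell^r$-hom-free with $|H|\ge(1/2-\xi)\binom nr$, where $\xi\le\gamma/2$. As long as the current $r$-graph, on $k$ vertices say, has a vertex of degree below $(1/2-\gamma)\binom{k-1}{r-1}$, delete that vertex. We end with an $r$-graph $H'$ on $n'$ vertices, where
\begin{equation}\label{eq:delete}
|H|\le|H'|+\Bigl(\frac12-\gamma\Bigr)\Bigl(\binom nr-\binom{n'}r\Bigr).
\end{equation}
In particular $\binom{n'}r\ge\frac\gamma2\binom nr$, so $n'$ is large. By $(*)$ and Lemma~\ref{lem:defect}(i), we may apply Lemma~\ref{lem:clean} to $H'$. It gives $|H'|\le b_r(n')$, so \eqref{eq:delete} yields
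\[
|H|\le\frac12\binom nr-\gamma\Bigl(\binom nr-\binom{n'}r\Bigr)+o(n^r).
\]
This proves that $\pi(C_\ell^r)\le1/2$, and also that $n-n'=O(\xi/\gamma)n+o(n)$. Moreover, \eqref{eq:delete} gives $b_r(n')-|H'|\le\xi\binom nr+o(n^r)$. By \eqref{eq:clean}, $H$ differs from a complete odd-bipartite $r$-graph in $O(\xi/\gamma)n^r+o(n^r)$ edges. This proves the stability statement.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:minus}]
We have $\pi(C_\ell^{r-})\le\pi(C_\ell^r)$. Theorem~\ref{thm:main} and Lemma~\ref{lem:parity}(i) therefore settle every case except that in which $r$ is even and $\gcd(r,\ell)=1$. In that case, suppose that $\pi(C_\ell^{r-})=1/2$. By Theorem~\ref{thm:main}(i), the extremal $r$-graphs are $o(1)$-close to the template. But then they contain $C_\ell^{r-}$, by Lemma~\ref{lem:parity}(iii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exact}]
Lemma~\ref{lem:parity}(i) gives both lower bounds. Let $H$ have $n$ vertices and at least $b_r(n)$ edges, and suppose that it is $C_\ell^r$-hom-free in case (i) or $F_\ell^r$-free in case (ii). In both cases $H$ is $C_\ell^r$-free. By Lemma~\ref{lem:defect}, it contains no $m$-defect, where $m=r$ in case (i) and $m=\ell$ in case (ii).

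Adding a vertex to the better part of a complete odd-bipartite $r$-graph shows that $b_r(k)-b_r(k-1)\ge\frac12\binom{k-1}{r-1}$. Repeatedly delete a vertex of degree below $\frac12\binom{k-1}{r-1}$, where $k$ is the current number of vertices. Each deletion increases the excess over $b_r(k)$ by at least one. So the final $r$-graph $H'$, on $n'$ vertices, satisfies
\[
|H'|\ge b_r(n')+(n-n').
\]
In particular $n'\to\infty$ as $n\to\infty$. By Theorem~\ref{thm:main}(i), $H'$ is $o(1)$-close to the template; the parts are nearly equal because the density tends to $1/2$. Lemma~\ref{lem:clean} now gives a complete odd-bipartite $\cT$ with $|H'\triangle\cT|\le-3(n-n')$. Therefore $n'=n$ and $H=\cT$.
\end{proof}

\section{Concluding remarks}\label{sec:remarks}

In Theorem~\ref{thm:exact}(ii), the number of removed edges cannot be reduced. Let $r=2s$ and $\ell\equiv s\pmod r$, and obtain $F$ from $C_\ell^r$ by removing at most $s-2$ edges. Then two residue classes of edges modulo $s$ remain intact. By Lemma~\ref{lem:parity}(i), every two-coloring of $F$ has at least two even edges. So adding any one edge to $\BB(X,Y)$ creates no copy of $F$, and $\ex(n,F)>b_r(n)$ for large $n$.

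When $r$ is odd, the bound $1/2$ is not attained, but it can be exponentially close to the truth.

\begin{proposition}
If $r$ is odd and $\gcd(r,\ell)=1$, then $\pi(C_\ell^r)\ge\frac12-\frac1{3^r-1}$.
\end{proposition}

\begin{proof}
Let $X$ contain a third of the vertices. Take all $r$-sets that meet $X$ in an odd number of vertices less than $r$, and repeat the construction inside $X$. The limiting density $\rho$ satisfies $\rho=\frac12(1-3^{-r})-3^{-r}+3^{-r}\rho$, which gives the stated value.

Every edge meets $X$ in an odd number of vertices, so this number is constant along a tight cycle. Membership in $X$ is then periodic along the cycle with periods $r$ and $\ell$, and hence constant. Thus a copy of $C_\ell^r$ lies inside $X$, and induction shows that none exists.
\end{proof}

Two problems remain. The first is to determine $\pi(C_\ell^r)$ for long cycles when $r/\gcd(r,\ell)$ is odd and greater than one. The case $r=3$ suggests that iterated constructions are needed. The second is to find the least valid $\ell_0$. Some restriction on the length is necessary, since $C_{r+1}^r$ is complete and has density $1-O(1/r)$~\cite{Pik}. For the codegree analogue, a bound quadratic in $r$ suffices~\cite{HLS,MR}. We do not know whether the same is true here.

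\end{document}
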